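\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\textup{\textbf{(S)}}}
\newcommand{\HL}{\textup{\textbf{(L)}}}
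\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks

\begin{document}
\title[Path-by-path well-posedness with Sobolev diffusion]{Path-by-path Well-posedness of It\^o Equations with Sobolev Diffusion Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that It\^o equations are well posed path by path under the standard assumptions for strong well-posedness. The diffusion coefficient $\sigma$ is bounded, uniformly elliptic, uniformly continuous in space and only measurable in time. Its gradient and the drift lie in localized $L^q_tL^p_x$ spaces with $\frac dp+\frac2q<1$. Degenerate Lipschitz coefficients are covered as well. Earlier results required $\sigma\in C^{1+}$, and $\sigma\in C^{2+}$ for such drifts; below $C^1$ the rough differential equation is not even defined. We show that, outside one null set, uncompensated Riemann sums of a Sobolev integrand converge along every path, adapted or not, that is controlled by the noise with a remainder of order $\gamma>\frac12$. The resulting integral equation has exactly one solution for every initial time and position. Every rough solution in Davie's sense solves it. The threshold is sharp: for $\gamma=\frac12$ uniqueness fails for a smooth elliptic $\sigma$.
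\end{abstract}
\maketitle

\section{Introduction}
Let $W$ be a $d'$-dimensional Brownian motion on a complete filtered probability space. This paper concerns the equation
\begin{equation}\label{sde}
\dif X_t=b(t,X_t)\dif t+\sigma(t,X_t)\dif W_t,\qquad t\in[0,1],
\end{equation}
in $\R^d$, with Borel coefficients. The time horizon $1$ is only a normalization.

There are two standard settings in which \eqref{sde} has a unique strong solution. One is It\^o's, with Lipschitz coefficients. The other goes back to Zvonkin \cite{Zvo74}, Veretennikov \cite{Ver80} and Krylov and R\"ockner \cite{KR05}, and was extended to Sobolev diffusion coefficients in \cite{Zha11,XXZZ}. There $\sigma$ is elliptic, and $b$ and $\nabla\sigma$ belong to $L^q_tL^p_x$ for exponents in
\[
\cJ:=\{(p,q)\in(2,\infty)^2:\ d/p+2/q<1\}.
\]
In both settings uniqueness is among adapted processes.

Path-by-path uniqueness asks for more: once a typical Brownian path is fixed, the equation should have one solution among all paths, including those that depend on the future of the noise. This does not follow from pathwise uniqueness \cite{SW20}. For additive noise it was proved by Davie \cite{Dav07} for bounded drifts, reproved by Shaposhnikov \cite{Sha16}, and extended to the Krylov--R\"ockner class by Anzeletti, L\^e and Ling \cite{ALL23}.

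For multiplicative noise the equation has so far been read as a rough differential equation (RDE) in the sense of Lyons \cite{Lyo98}. Davie \cite[Section 4]{Dav08} proved almost sure uniqueness for the driftless It\^o RDE with $\sigma\in C^{1+\eps}$; see also \cite{BL20}. In \cite{Dav11} he outlined a proof for bounded drifts and elliptic $\sigma\in C^{1+\eps}$. Fractional noise is treated in \cite{DG24}. The closest result to ours is that of Hao and L\^e \cite[Theorem 1.5]{HL26}. It allows Krylov--R\"ockner drifts, provided that $\sigma$ is elliptic, $C^{2+\eps}$ in space and of bounded variation in time. They point out that the strong theory needs much less of $\sigma$.

This gap cannot be closed by sharper RDE estimates. An RDE solution is defined through an expansion containing the term $(\nabla\sigma\,\sigma)(s,Y_s)\mathbb W_{s,t}$, where $\mathbb W$ is the iterated integral. That term has no meaning if $\sigma$ is only Lipschitz or Sobolev. We close the gap by showing that the term is not needed: ordinary Riemann sums converge, simultaneously along all candidate solutions.

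For an interval $I$ and a ball $B$, write $\|f\|_{p,q;I\times B}:=\|f\|_{L^q(I;L^p(B))}$. Let $\widetilde{\mathbb L}^p_q$ be the set of Borel functions with $\sup_z\|f\|_{p,q;[0,1]\times B(z,1)}<\infty$, and put
\[
\cK:=\bigcup_{(p,q)\in\cJ}\widetilde{\mathbb L}^p_q .
\]

\begin{assumption}\label{ass}
One of the following conditions holds.
\begin{itemize}
\item[\HS] We have $d=d'\ge2$ and $|\nabla\sigma|,|b|\in\cK$. The function $\sigma(t,\cdot)$ is uniformly continuous, uniformly in $t$, and $c_0^{-1}|\xi|\le|\sigma(t,x)\xi|\le c_0|\xi|$ for some $c_0\geq1$ and all $t,x,\xi$.
\item[\HL] The functions $\sigma$ and $b$ are Lipschitz in $x$, uniformly in $t$, and $\sigma(\cdot,0)$ and $b(\cdot,0)$ are bounded.
\end{itemize}
\end{assumption}

Condition \HS{} is the hypothesis of \cite[Theorem 1.1]{XXZZ}. It allows, for example, $\sigma(x)=(1+|x|^\delta\wedge1)\mathbb I$ with any $\delta>0$. The restriction $d\ge2$ comes from that reference and is used nowhere else.

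An \emph{integrand} is a Borel matrix-valued function $g(t,x)$ with $d'$ columns and the following regularity. Under \HS{} it is bounded and continuous in $x$, and $|\nabla g|\in\cK$. Under \HL{} it satisfies the same condition as $\sigma$. Following Kunita \cite{Kun90}, we record the noise through the continuous versions of the random fields
\[
M_t(x):=\int_0^t\sigma(r,x)\dif W_r,\qquad G_t(x):=\int_0^tg(r,x)\dif W_r .
\]
Increments are written $Y_{s,t}:=Y_t-Y_s$. If $\sigma$ does not depend on time, then $M_{s,t}(x)=\sigma(x)W_{s,t}$, and the definitions below involve nothing but the path $W(\omega)$. A \emph{control} is a continuous superadditive function $w(s,t)\geq0$ with $w(t,t)=0$.

\begin{definition}\label{def:con}
Fix $\omega$. A continuous path $Y:[t_0,t_1]\to\R^d$, where $[t_0,t_1]\subset[0,1]$, is \emph{controlled} if there are $\gamma>\frac12$, $L<\infty$ and a control $w$ such that
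\begin{equation}\label{con}
|Y_{s,t}-M_{s,t}(Y_s)|\le L(t-s)^\gamma+w(s,t),\qquad t_0\le s\le t\le t_1 .
\end{equation}
\end{definition}

This is a weak form of Gubinelli's notion \cite{Gub04}. The control leaves room for any continuous perturbation of bounded variation, such as a drift. For a grid $\pi=\tau+h\Z$, define
\[
S^g_\pi(Y)_{s,t}:=\sum G_{u,v}(Y_u),
\]
where the sum runs over consecutive points $u<v$ of $(\pi\cap[s,t])\cup\{s,t\}$. For time-independent $g$ this is F\"ollmer's sum $\sum g(Y_u)W_{u,v}$ \cite{Fol81}. Let $\pi_n:=2^{-n}\Z$.

\begin{definition}\label{def:sol}
A controlled path $Y$ is a \emph{path-by-path solution} of \eqref{sde} on $[t_0,t_1]$ if $\int_{t_0}^{t_1}|b(r,Y_r)|\dif r<\infty$ and
\begin{equation}\label{eq}
Y_t=Y_{t_0}+\int_{t_0}^tb(r,Y_r)\dif r+\lim_{n\to\infty}S^\sigma_{\pi_n}(Y)_{t_0,t},\qquad t\in[t_0,t_1].
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
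Under Assumption \ref{ass} there is an event of full probability on which the following holds. For every $[t_0,t_1]\subset[0,1]$ and every $x\in\R^d$, equation \eqref{sde} has exactly one path-by-path solution on $[t_0,t_1]$ that starts from $x$. These solutions form a continuous semiflow. For each fixed $(t_0,x)$ the solution coincides almost surely with the strong solution.
\end{theorem}

Theorem \ref{thm:main} rests on an integration theorem, which also shows that the dyadic grid in \eqref{eq} plays no special role.

\begin{theorem}\label{thm:int}
Let Assumption \ref{ass} hold and let $g$ be an integrand. Almost surely, for every controlled path $Y$, the limit
\[
\int_s^tg(r,Y_r)\dif W_r:=\lim_{h\downarrow0}S^g_{\tau+h\Z}(Y)_{s,t}
\]
exists uniformly in $\tau\in\R$ and $[s,t]\subset[t_0,t_1]$. It is additive and continuous in $(s,t)$. If $Y$ is an adapted process with controlled paths, the limit is almost surely the It\^o integral.
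\end{theorem}

For time-independent $g$, averaging over $\tau$ identifies this limit with the forward integral of Russo and Vallois \cite{RV93}. Pathwise constructions of the It\^o integral are classical for one given adapted integrand \cite{Bic81,Kar95}; see \cite{AC26} for weakly differentiable functions of $W$ itself. In Theorem \ref{thm:int} one null set serves for all $Y$, and $Y$ need not be adapted.

Whenever the RDE makes sense, its solutions are solutions in the sense of Definition \ref{def:sol}; see Proposition \ref{prop:rde}. Theorem \ref{thm:main} therefore contains the uniqueness statement of \cite{HL26} for $d\geq2$. The next result shows that the exponent in Definition \ref{def:con} cannot be lowered.

\begin{theorem}\label{thm:sharp}
Let $d=d'=2$ and $b=0$. There are $x\in\R^2$ and a time-independent, uniformly elliptic $\sigma\in C_b^\infty$ with the following property. Almost surely there is a continuous path on $[0,1]$, different from the strong solution, that starts from $x$ and satisfies \eqref{eq} as well as \eqref{con} with $\gamma=\frac12$ and $w=0$.
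\end{theorem}

\begin{remark}
It is asked in \cite[Remark 1.6]{HL26} whether the exceptional set can be chosen independently of the Borel representative of $b$. It cannot. Take $\sigma=\mathbb I$ and $b=0$, fix any $\omega$ and a unit vector $e$, and put $b'(t,y):=e\1_{\{y=W_t(\omega)+te\}}$. Then $b'=b$ almost everywhere, but both $W_t(\omega)$ and $W_t(\omega)+te$ solve the equation with drift $b'$.
\end{remark}

\subsection*{Methods}
The last step of the proof is the comparison of a solution with the stochastic flow, as in \cite{Dav08,Sha16,ALL23,HL26}. The work lies in estimating the local error without rough path calculus.

Cut time into blocks of length $H$. On most blocks a controlled path stays within $H^\gamma$ of a strong solution started from a lattice point. There are only polynomially many such solutions, so martingale inequalities hold for all of them at once. Since $H^\gamma\ll H^{1/2}$, there is room for a finer time scale $h$ with $H^\gamma\ll h^{1/2}\ll H^{1/2}$. At that scale the path cannot be distinguished from an adapted one, and yet each block contains enough steps to produce cancellation.

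For Sobolev coefficients the gain is proportional to a local norm of $\nabla\sigma$ near the path. We must then exclude that a non-adapted path lingers near the singularities. This is done by an occupation estimate, Theorem \ref{thm:occ}, proved by an induction on scales.

The idea of approximating non-adapted paths by a small family of adapted ones, and the passage from continuous to Borel drifts through open sets of small measure, originate in \cite{Dav07}. Summing integrals along restarted solutions is in the spirit of nonlinear Young integration \cite{CG16} and of \cite{HL26}.

\subsection*{Structure of the paper}
Section \ref{sec:2} collects facts on strong solutions and sets up the approximation of controlled paths. Section \ref{sec:3} contains the regularization estimates and proves Theorem \ref{thm:int}. Section \ref{sec:4} proves Theorem \ref{thm:main} and compares our solutions with those of the RDE. Theorem \ref{thm:sharp} is proved in Appendix \ref{app}.

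\subsection*{Notation}
\begin{itemize}
\item $\|\cdot\|_k$ is the norm of $L^k(\Omega)$. Constants in moment estimates are deterministic.
\item $H:=2^{-m}$ throughout, and $\cD_m$ is the set of dyadic subintervals of $[0,1]$ of length $H$. We write $w(K):=w(s,t)$ for $K=[s,t]$.
\item In almost sure estimates, $\lesssim$ hides a constant that may depend on $\omega$ and on the fixed functions and parameters, but not on $m$, the grid or the path $Y$. Such estimates are asserted for $m\ge m_0$, where $m_0$ has the same dependence.
\item $\kappa\in(0,\frac14)$ is a rational number, chosen small after all other exponents.
\end{itemize}

\section{SDEs and controlled paths}\label{sec:2}
From now on Assumption \ref{ass} holds and an integrand $g$ is fixed. Under \HS, choose $(p,q)\in\cJ$ with $|\nabla g|\in\widetilde{\mathbb L}^p_q$. Let $\vartheta<1$ be the largest value of $d/p+2/q$ among the three pairs of exponents attached to $\nabla g$, $\nabla\sigma$ and $b$. Under \HL, set $p=q=\infty$ and $\vartheta=0$. In both cases let $\alpha:=1-d/p$.

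Morrey's inequality gives, for almost every $r$ and every ball $B$,
\begin{equation}\label{mor}
|g(r,x)-g(r,y)|\le C|x-y|^\alpha\|\nabla g(r)\|_{L^p(B)},\qquad x,y\in B,
\end{equation}
with $C$ independent of $B$. Hence, for every interval $I$ and every path $y$,
\begin{equation}\label{mor2}
\Big(\int_I|g(r,y_r)-g(r,x)|^2\dif r\Big)^{1/2}\le C\sup_{r\in I}|y_r-x|^\alpha\,|I|^{\frac12-\frac1q}.
\end{equation}
Under \HS{} we use the boundedness of $g$ here when $|y_r-x|\geq1$. The same inequalities hold for $\sigma$ with its own exponents.

\subsection{Strong solutions}
The next proposition contains everything that we take from the strong theory.

\begin{proposition}\label{prop:strong}
For each $(s,x)$, equation \eqref{sde} has a unique strong solution $X^{s,x}$ with $X^{s,x}_s=x$. For every $k\ge1$ the following estimates hold, uniformly in $s\le u\le t$ and $x,y\in\R^d$.
\begin{enumerate}[(i)]
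\item $\|\sup_{t}|X^{s,x}_t-X^{s,y}_t|\|_k\le C|x-y|$.
\item Under \HS, if $p',q'\in(1,\infty)$ and $d/p'+2/q'<2$, then
\[
\Big\|\int_u^t|f|(r,X^{s,x}_r)\dif r\Big\|_k\le C(t-u)^{1-\frac d{2p'}-\frac1{q'}-\kappa}\sup_z\|f\|_{p',q';[u,t]\times B(z,1)} .
\]
\item Under \HS, for bounded Borel $\varphi$ and $t>s$,
\[
|\E\varphi(X^{s,x}_t)-\E\varphi(X^{s,y}_t)|\le C\|\varphi\|_\infty(t-s)^{-1/2}|x-y|.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Under \HL{} this is classical. Under \HS{} we apply \cite[Theorem 1.1]{XXZZ} to the coefficients shifted in time by $s$. The constants depend on the coefficients only through the quantities in \HS, so they are uniform in $s$; compare \cite[Section 3.1]{HL26}. Estimate (i) is \cite[(4.10)]{XXZZ}.

Part (i) of that theorem states that
\[
\E\Big[\int_u^t|f|(r,X_r^{s,x})\dif r\,\Big|\,\cF_u\Big]\le C\sup_z\|f\|_{p',q'';[u,t]\times B(z,1)}\quad\text{if }\tfrac d{p'}+\tfrac2{q''}<2 .
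\]
Khasminskii's iteration gives the same bound for the $L^k(\Omega)$ norm. Taking $1/q''$ close to $1-d/(2p')$ and using H\"older's inequality in time, we obtain (ii).

Parts (ii) and (iii) of that theorem state that $\sup_x\E\sup_t|\nabla X_t^{s,x}|^k<\infty$ and that, for $\varphi\in C^1_b$ and almost every $x$,
\[
\nabla\E\varphi(X^{s,x}_t)=\frac1{t-s}\E\Big[\varphi(X^{s,x}_t)\int_s^t\sigma^{-1}(r,X^{s,x}_r)\nabla X^{s,x}_r\dif W_r\Big].
\]
This gives (iii) for $\varphi\in C_b^1$. That is a bound in total variation, so it extends to Borel $\varphi$.
\end{proof}

The Burkholder--Davis--Gundy (BDG) inequality, together with (ii) or linear growth, gives $\|\sup_{r\in[u,t]}|X^{s,x}_{u,r}|\|_k\le C(t-u)^{1/2}$, locally uniformly in $x$. Combine this with (i), the Markov property, \eqref{mor2} and Kolmogorov's criterion. We obtain versions such that almost surely, for all $\kappa$ and on bounded sets,
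\begin{align}
|X^{s,x}_t-X^{s',x'}_{t'}|&\lesssim\big(|x-x'|+|s-s'|^{1/2}+|t-t'|^{1/2}\big)^{1-\kappa},\label{holX}\\
|G_t(x)-G_{t'}(x')|&\lesssim\big(|x-x'|^\alpha+|t-t'|^{1/2}\big)^{1-\kappa},\label{holG}
\end{align}
and $M$ satisfies the analogue of \eqref{holG}. By pathwise uniqueness and continuity, almost surely
\begin{equation}\label{flow}
X^{s,x}_s=x,\qquad X^{s,x}_t=X^{u,X^{s,x}_u}_t\qquad\text{for all }s\le u\le t,\ x\in\R^d .
\end{equation}
The details of this standard construction are as in Steps 1 and 2 of the proof of \cite[Theorem 5.1]{HL26}.

\subsection{Lattice estimates}
The fields $X^{s,x}_t$, $M_t(x)$, $G_t(x)$, $G_{u,v}(X^{s,x}_u)$ and $\|g(\cdot,x)-g(\cdot,y)\|_{L^2([u,v])}$ are locally H\"older continuous in all their arguments, with a deterministic exponent. Fix an integer $N\ge5$ so large that moving the arguments by $O(H^{N-1})$ changes each field by $\lesssim H^4$ on bounded sets. Let $\Lambda_m:=H^N\Z^d$. To \emph{round} a number means to replace it by an adjacent multiple of $H^N$.

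A family indexed by $m$ is \emph{polynomial} if it has at most $C2^{Cm}$ members at level $m$.

\begin{lemma}\label{lem:BC}
\begin{enumerate}[(i)]
\item Let $(\xi_{m,i})$ be a polynomial family of random variables. Suppose that $\|\xi_{m,i}\|_k\le C_ka_{m,i}$ for every $k$, with deterministic $a_{m,i}$. Then almost surely $|\xi_{m,i}|\lesssim H^{-\kappa}a_{m,i}$.
\item Almost surely, for large $m$, every member $Q$ at level $m$ of a polynomial family of continuous local martingales with $Q_0=0$ and $\langle Q\rangle_1\le4^m$ satisfies
\[
|Q_1|\lesssim m\big(\langle Q\rangle_1^{1/2}+H^4\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) use Markov's inequality with large $k$ and the Borel--Cantelli lemma. For (ii) we may assume that $Q$ is scalar. The exponential inequality gives
\[
\mathbb P\big(|Q_1|\ge m2^j,\ \langle Q\rangle_1\le4^j\big)\le2e^{-m^2/2}.
\]
Sum over the family and over $-4m\le j\le m$, and apply the Borel--Cantelli lemma.
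\end{proof}

\begin{lemma}\label{lem:field}
Almost surely, for $x,y$ in any given bounded set and all $s\le t$,
\begin{align}
|X^{s,x}_t-x-M_{s,t}(x)|&\lesssim(t-s)^\gamma\qquad\text{for each }\gamma<1-\vartheta/2,\label{Xcon}\\
|G_{s,t}(x)-G_{s,t}(y)|&\lesssim m\big(\|g(\cdot,x)-g(\cdot,y)\|_{L^2([s,t])}+H^4\big).\label{Gest}
\end{align}
\end{lemma}
\begin{proof}
The expression in \eqref{Xcon} equals
\[
\int_s^tb(r,X_r^{s,x})\dif r+\int_s^t[\sigma(r,X^{s,x}_r)-\sigma(r,x)]\dif W_r .
\]
Its $L^k$ norm is at most $C(t-s)^{1-\vartheta/2-\kappa}$. For the first term this follows from Proposition \ref{prop:strong}(ii) or linear growth. For the second it follows from the BDG inequality and \eqref{mor2} for $\sigma$. Given $s<t$, choose $m$ with $H/2<t-s\le H$, round $s,t,x$ and apply Lemma \ref{lem:BC}(i). This proves \eqref{Xcon}. For \eqref{Gest}, round $s,t,x,y$ and apply Lemma \ref{lem:BC}(ii).
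\end{proof}

\subsection{Controlled paths}
Let $\cC_{\gamma,L}=\cC_{\gamma,L}(\omega)$ be the set of paths $Y:[t_0,t_1]\to B(0,L)$, with arbitrary $[t_0,t_1]$, that satisfy \eqref{con} with $w(t_0,t_1)\le L$. These sets grow as $\gamma$ decreases. It therefore suffices to treat integer $L$ and rational $\gamma$ with
\begin{equation}\label{gam}
\tfrac12<\gamma<1-\tfrac\vartheta2 ,
\end{equation}
and we may decrease $\gamma$ further at the start of any proof. All estimates below are uniform over $Y\in\cC_{\gamma,L}$.

Let $\cD_m(Y)$ be the set of $K\in\cD_m$ contained in $[t_0,t_1]$. For $K=[s,t]\in\cD_m(Y)$, let $z_K\in\Lambda_m$ be a point nearest to $Y_s$, and put
\[
X^K:=X^{s,z_K},\qquad \rho_m:=H^{\frac12-\kappa},\qquad B_K:=B(Y_s,\rho_m).
\]
Although $z_K$ may depend on the whole Brownian path, $X^K$ belongs to a deterministic polynomial family of adapted processes. Integrals along $X^K$, stochastic ones included, are computed for each member of this family and then evaluated at $z_K$.

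By \eqref{con} and \eqref{Xcon},
\begin{equation}\label{close}
|X^K_r-X^{s,Y_s}_r|\lesssim H^4,\qquad|X^K_r-Y_r|\lesssim H^\gamma+w(K),\qquad r\in K .
\end{equation}
By \eqref{holX} with $\kappa/2$ in place of $\kappa$, for all large $n$,
\begin{equation}\label{osc}
\osc_I X^{s,z}\le\rho_n/4\qquad\text{if }|I|\le2^{-n},\ I\subset[s,1],\ |z|\le L+1 .
\end{equation}
Call $K$ \emph{good} if $w(K)\le H^\gamma$, and \emph{bad} otherwise. At most $LH^{-\gamma}$ blocks are bad. During $K$ the path $X^K$ stays in $B(z_K,\rho_m/2)\subset B_K$. If $K$ is good, then $Y$ stays in $B_K$ too.

\section{Regularization estimates}\label{sec:3}

\subsection{An occupation estimate}
The first estimate is a substitute for Krylov's inequality along non-adapted paths.

\begin{theorem}\label{thm:occ}
Assume \HS. Let $f\in\widetilde{\mathbb L}^{p'}_{q'}$ with $(p',q')\in\cJ$, and put $\ell:=p'\wedge q'$ and $\beta:=1-\frac d{2p'}-\frac1\ell$. There is a deterministic $c>0$, independent of $\kappa$, such that almost surely, for $Y\in\cC_{\gamma,L}$,
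\begin{align}
H^\beta\sum_{K\in\cD_m(Y)}\|f\|_{p',\ell;K\times B_K}&\lesssim H^{-c\kappa},\label{occ1}\\
\sum_{K\in\cD_m(Y)}\int_K|f|(r,X^K_r)\dif r&\lesssim H^{-\kappa}.\label{occ2}
\end{align}
\end{theorem}
\begin{proof}
Let $\vartheta':=d/p'+2/q'$. Decreasing $\gamma$, we assume $\gamma<1-\vartheta'/2$. Fix $\theta\in(\frac12,1)$ with
\[
\theta\gamma>\tfrac12,\qquad\theta(1-\gamma)>\vartheta'/2 .
\]
Let $\Sigma_m$ be the supremum of the left side of \eqref{occ1} over $Y\in\cC_{\gamma,L}$.

\textbf{Step 1 (bounds on one block).} By H\"older's inequality in time,
\begin{equation}\label{triv}
H^\beta\|f\|_{p',\ell;K\times B_K}\lesssim H^{1-\vartheta'/2}.
\end{equation}
Next, let $f_n$ be deterministic Borel functions. Since $p'>d$ and $\ell>2$, Proposition \ref{prop:strong}(ii) applies with the exponents $(p',\ell)$. Use it for $f_n\1_{B(z,\rho_m/2)}$ along $X^{s,z}$, where $m\le n\le2m$, $[s,t]\in\cD_m$ and $z\in\Lambda_m\cap B(0,L+1)$. Lemma \ref{lem:BC}(i) gives
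\begin{equation}\label{kry}
\int_K|f_n|(r,X^K_r)\dif r\lesssim H^{\beta-\kappa}\|f_n\|_{p',\ell;K\times B(z_K,\rho_m/2)} .
\end{equation}
With $f_n=f$ this shows that \eqref{occ2} follows from \eqref{occ1}, because $\kappa$ is arbitrary.

\textbf{Step 2 (good blocks).} Let $h=2^{-n}$ and $m=\lceil\theta n\rceil$. Define
\[
f_n(r,x):=h^{\beta-1}\|f\|_{p',\ell;I\times B(x,2\rho_n)}\qquad\text{for }r\text{ in the interior of }I\in\cD_n,
\]
and $f_n:=0$ at the grid times. Let $K\in\cD_m(Y)$ be good, and let $I=[u,v]\in\cD_n$ lie in $K$. Since $H^\gamma\le h^{1/2}$, \eqref{close} and \eqref{osc} give $|Y_u-X^K_r|\le\rho_n$ for $r\in I$ and large $n$. Thus $B_I\subset B(X^K_r,2\rho_n)$, and
\begin{equation}\label{dom}
h^\beta\sum_{I\subset K}\|f\|_{p',\ell;I\times B_I}\le\int_Kf_n(r,X^K_r)\dif r .
\end{equation}
Put $B:=B(z_K,\rho_m/2)$. As $\rho_n/\rho_m\to0$, the $2\rho_n$-neighbourhood of $B$ lies in $B_K$ for large $n$. Since $\ell\le p'$, Minkowski's integral inequality and Fubini's theorem give, for $r\in I$,
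\[
\|f_n(r)\|_{L^{p'}(B)}\le Ch^{\beta-1}\rho_n^{d/p'}\|f\|_{p',\ell;I\times B_K}.
\]
Take the $L^\ell(K)$ norm and use $\beta-1+\frac1\ell=-\frac d{2p'}$. The result is
\[
\|f_n\|_{p',\ell;K\times B}\le Ch^{-\kappa}\|f\|_{p',\ell;K\times B_K}.
\]
By \eqref{dom} and \eqref{kry}, the intervals $I$ in good blocks contribute $\lesssim h^{-2\kappa}\Sigma_m$ to $\Sigma_n$.

\textbf{Step 3 (induction on scales).} Every other $I\in\cD_n(Y)$ lies in a bad block, or in one of at most two blocks not contained in $[t_0,t_1]$. By \eqref{triv} at level $n$, these intervals contribute
\[
\lesssim H^{-\gamma}\,\frac Hh\,h^{1-\vartheta'/2}\le h^{\theta(1-\gamma)-\vartheta'/2}\le1 .
\]
Hence $\Sigma_n\lesssim1+2^{2\kappa n}\Sigma_{\lceil\theta n\rceil}$. The number $\chi:=\limsup_nn^{-1}\log_2(1+\Sigma_n)$ is finite by \eqref{triv}, and it satisfies $\chi\le2\kappa+\theta\chi$. This proves \eqref{occ1} with $c=3/(1-\theta)$.
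\end{proof}

\subsection{The drift part}
A weak form of Davie's estimate, for bounded functions only, is enough for our purposes.

\begin{lemma}\label{lem:davie}
Assume \HS. For bounded Borel $\varphi$ and $k\ge2$,
\[
\Big\|\int_s^t[\varphi(r,X^{s,x}_r)-\varphi(r,X^{s,y}_r)]\dif r\Big\|_k\le C\|\varphi\|_\infty(t-s)^{3/4}|x-y|^{1/2}.
\]
\end{lemma}
\begin{proof}
We may assume $\|\varphi\|_\infty\le1$ and $0<|x-y|\le(t-s)^{1/2}$. Cut $[s,t]$ into $j$ intervals $[r_i,r_{i+1}]$ of length $\delta$, and let $\xi_i$ be the corresponding parts of the integral. By the Markov property and Proposition \ref{prop:strong}(iii),
\[
|\E[\xi_i|\cF_{r_i}]|\le C\delta^{1/2}|X^{s,x}_{r_i}-X^{s,y}_{r_i}|.
\]
The martingale differences $\xi_i-\E[\xi_i|\cF_{r_i}]$ are bounded by $4\delta$. Burkholder's inequality and Proposition \ref{prop:strong}(i) give
\[
\Big\|\sum_i\xi_i\Big\|_k\le C(t-s)j^{-1/2}+Cj^{1/2}(t-s)^{1/2}|x-y| .
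\]
Choose $j=\lceil(t-s)^{1/2}/|x-y|\rceil$.
\end{proof}

\begin{theorem}\label{thm:drift}
There is $\eps>0$ such that almost surely, for $Y\in\cC_{\gamma,L}$, we have $\int_{t_0}^{t_1}|b(r,Y_r)|\dif r<\infty$ and
\begin{equation}\label{drift}
\sum_{K\in\cD_m(Y)}\Big|\int_K[b(r,Y_r)-b(r,X^K_r)]\dif r\Big|\lesssim H^\eps .
\end{equation}
\end{theorem}
\begin{proof}
Under \HL{} the sum is $\lesssim H^\gamma$ by \eqref{close}. Assume \HS, and let $f$ be a component of $b\1_{B(0,L+1)}$.

\textbf{Step 1 (consecutive levels).} Let $F\in\cK$, possibly taking the value $+\infty$. We claim that for some $\eps>0$, almost surely,
\begin{equation}\label{Delta}
\Delta_m(F):=\sum_{K\in\cD_m(Y)}\ \sum_{K'\in\cD_{m+1},\,K'\subset K}\Big|\int_{K'}[F(r,X^K_r)-F(r,X^{K'}_r)]\dif r\Big|\lesssim H^\eps .
\end{equation}
Fix $\gamma'\in(\frac12,\gamma)$ and $0<\eta<\min\{\frac{\gamma'}2-\frac14,1-\gamma\}$. Since $\cJ$ is open, $|F|^{1+\zeta}\in\cK$ for some $\zeta>0$. Put $\varphi_m:=F\1_{\{|F|\le H^{-\eta}\}}$. Then $|F-\varphi_m|\le H^{\eta\zeta}|F|^{1+\zeta}$, so \eqref{occ2} at levels $m$ and $m+1$ gives
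\[
\Delta_m(F-\varphi_m)\lesssim H^{\eta\zeta-\kappa}.
\]
The bad blocks contribute $\lesssim H^{1-\gamma-\eta}$ to $\Delta_m(\varphi_m)$.

If $K=[s,t]$ is good and $K'=[s',t']$, then $|X^K_{s'}-z_{K'}|\le H^{\gamma'}$ for large $m$, by \eqref{close}. For deterministic $z\in\Lambda_m$ and $z'\in\Lambda_{m+1}$ in $B(0,L+1)$, consider
\[
\xi:=\1_{\{|X^{s,z}_{s'}-z'|\le H^{\gamma'}\}}\int_{K'}[\varphi_m(r,X^{s,z}_r)-\varphi_m(r,X^{s',z'}_r)]\dif r .
\]
Conditioning on $\cF_{s'}$ and using Lemma \ref{lem:davie}, we get $\|\xi\|_k\le C_kH^{3/4+\gamma'/2-\eta}$. These variables form a polynomial family. By Lemma \ref{lem:BC}(i), the good blocks contribute $\lesssim H^{\gamma'/2-1/4-\eta-\kappa}$. This proves \eqref{Delta}.

\textbf{Step 2 (a majorant).} Let $\|\cdot\|$ be the norm of $L^{q'}([0,1];L^{p'}(\R^d))$, where $(p',q')\in\cJ$ is the pair attached to $b$. Choose continuous, compactly supported $f_i$, $i\geq0$, with $f_0=0$ and $\|f-f_i\|\le C4^{-i}$. Write $|f-f_i|=\sum_jc_j\1_{E_j}$ with $c_j\geq0$ and bounded Borel sets $E_j$. Replace each $E_j$ by a bounded open set containing it whose additional measure is small enough. This produces a lower semicontinuous $F_i\ge|f-f_i|$ with $\|F_i\|\le C4^{-i}$. The function $F:=\sum_i2^iF_i$ is lower semicontinuous, belongs to $\cK$, and satisfies
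\begin{equation}\label{maj}
|f-f_i|\le2^{-i}F\quad\text{everywhere}.
\end{equation}

\textbf{Step 3 (identification).} We work on an event where Step 1 holds for the two functions $f$ and $F$. Fix $K\in\cD_m(Y)$. For $j\ge m$, let $Y^j$ be the path on $K$ that equals $X^{K'}$ in the interior of each $K'\in\cD_j$ with $K'\subset K$. By \eqref{close} and the continuity of $w$, $Y^j\to Y$ uniformly away from the dyadic times. By \eqref{Delta}, the integrals $\int_Kf(r,Y^j_r)\dif r$ and $\int_KF(r,Y^j_r)\dif r$ converge as $j\to\infty$. We may assume $\eps\le\frac12$. Fatou's lemma, \eqref{Delta}, \eqref{kry} and \eqref{triv} give
\begin{equation}\label{Fbd}
\int_KF(r,Y_r)\dif r\le\lim_j\int_KF(r,Y^j_r)\dif r\lesssim\int_KF(r,X^K_r)\dif r+H^\eps\lesssim H^\eps .
\end{equation}
The interval $(t_0,t_1)$ is a union of finitely many dyadic intervals of level $m_0$ and at most two of each higher level. Since $|f|\le F$, \eqref{Fbd} shows that $f(r,Y_r)$ is integrable.

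Each $f_i$ is continuous, so \eqref{maj} and \eqref{Fbd} give
\[
\limsup_j\Big|\int_K[f(r,Y^j_r)-f(r,Y_r)]\dif r\Big|\lesssim2^{-i}\quad\text{for every }i.
\]
Thus $\int_Kf(r,Y^j_r)\dif r\to\int_Kf(r,Y_r)\dif r$. The sum in \eqref{drift}, with $f$ in place of $b$, is therefore at most $\sum_{j\ge m}\Delta_j(f)\lesssim H^\eps$. For large $m$ the paths $Y$ and $X^K$ stay in $B(0,L+1)$ during $K$, so \eqref{drift} follows.
\end{proof}

\subsection{The stochastic integral part}
Write $S_\pi(J):=S^g_\pi(Y)_{s,t}$ for $J=[s,t]$, and put
\[
A_K:=\int_Kg(r,X^K_r)\dif W_r,\qquad K\in\cD_m(Y).
\]
By \eqref{gam}, $\frac1q+\frac{\gamma d}p\le\gamma\vartheta\le\vartheta-\frac{\vartheta^2}2<\frac12$. We can therefore fix $\eta\in(0,\frac18)$ with
\begin{equation}\label{eta}
\eta<\alpha(\gamma-\tfrac12),\qquad2\eta<\tfrac12-\tfrac1q-\tfrac{\gamma d}p .
\end{equation}
Call the grid $\pi=\tau+h\Z$ \emph{$m$-admissible} if $H^{1+2\eta}\le h\le H^{1+\eta}$. Such a grid cuts each block into $\lesssim H^{-2\eta}$ intervals.

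\begin{proposition}\label{prop:two}
There is $\eps>0$ such that almost surely, for all $Y\in\cC_{\gamma,L}$, all $m$-admissible grids $\pi$ and all intervals $J\subset[t_0,t_1]$,
\begin{align}
\sum_{K\in\cD_m(Y)}|S_\pi(K)-A_K|&\lesssim H^\eps,\label{two1}\\
\Big|S_\pi(J)-\sum_{K\in\cD_m(Y),\,K\subset J}S_\pi(K)\Big|&\lesssim H^\eps.\label{two2}
\end{align}
\end{proposition}
\begin{proof}
Put $\nu_K:=\|\nabla g\|_{p,2;K\times B_K}$. Under \HS, H\"older's inequality in time and \eqref{occ1} for $f=|\nabla g|$ give
\begin{equation}\label{nu}
\sum_{K\in\cD_m(Y)}\nu_K\lesssim H^{-\alpha/2-c\kappa}.
\end{equation}
Under \HL{} this holds because $\nu_K\lesssim H^{1/2}$. Write $S_\pi(K)-A_K=R^1_K+R^2_K$, where
\[
R^1_K:=\sum\big[G_{u,v}(Y_u)-G_{u,v}(X^K_u)\big],\qquad R^2_K:=\sum G_{u,v}(X^K_u)-A_K .
\]
Both sums run over the intervals $[u,v]$ into which $\pi$ cuts $K$.

\textbf{Step 1 (replacing $Y$ by an adapted path).} Let $K$ be good. By \eqref{Gest}, \eqref{mor}, \eqref{close} and the Cauchy--Schwarz inequality,
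\[
|R^1_K|\lesssim m\sum\big(H^{\alpha\gamma}\|\nabla g\|_{p,2;[u,v]\times B_K}+H^4\big)\lesssim m\big(H^{\alpha\gamma-\eta}\nu_K+H^3\big).
\]
By \eqref{nu}, the good blocks contribute $\lesssim m\big(H^{\alpha(\gamma-1/2)-\eta-c\kappa}+H^2\big)$.

If $K$ is bad, then $|Y_u-X^K_u|\lesssim w(K)$ and $w(K)^\alpha\le w(K)H^{-\gamma d/p}$. Using \eqref{mor2} in place of \eqref{mor}, we get
\begin{equation}\label{bad}
\sum_{K\text{ bad}}|R^1_K|\lesssim m\sum_{K\text{ bad}}H^{-2\eta}\big(w(K)^\alpha H^{\frac12-\frac1q}+H^4\big)\lesssim m\big(H^{\frac12-\frac1q-\frac{\gamma d}p-2\eta}+H^2\big).
\end{equation}
By \eqref{eta}, all these exponents are positive when $\kappa$ is small.

\textbf{Step 2 (martingale cancellation).} The points of $\pi$ inside $K=[s,t]$ have the form $s+\tau'+ih$ with $0\le i\le j$. Round $\tau'$ and $h$ downwards. Each point stays in $K$ and moves by $O(H^{N-1})$, so $R^2_K$ changes by $\lesssim H^3$. The rounded partitions have mesh at most $2h$ and form a deterministic polynomial family.

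Fix one of them, and let $u(r)$ be its last point before $r$. For deterministic $z\in\Lambda_m$, the variable $X^{s,z}_u$ is $\cF_u$-measurable. Hence, almost surely,
\[
\sum G_{u,v}(X^{s,z}_u)-\int_Kg(r,X^{s,z}_r)\dif W_r=\int_K\big[g(r,X^{s,z}_{u(r)})-g(r,X^{s,z}_r)\big]\dif W_r .
\]
Apply Lemma \ref{lem:BC}(ii) to this polynomial family of martingales, and then take $z=z_K$. The path $X^K$ stays in $B_K$ and oscillates by $\lesssim h^{1/2-\kappa}$ on each interval of the partition. By \eqref{mor}, the quadratic variation is $\lesssim h^{2\alpha(1/2-\kappa)}\nu_K^2$. Together with \eqref{nu} this gives
\begin{equation}\label{R2}
\sum_K|R^2_K|\lesssim m\sum_K\big(h^{\alpha(1/2-\kappa)}\nu_K+H^3\big)\lesssim m\big(H^{\alpha\eta/2-(c+2)\kappa}+H^2\big).
\end{equation}
Steps 1 and 2 prove \eqref{two1}.

\textbf{Step 3 (inserting the block endpoints).} By \eqref{holG}, every term of a Riemann sum is $\lesssim h^{1/3}$. The at most two incomplete blocks in $J$ therefore contribute $\lesssim H^{1/3-2\eta}$.

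An interval $[u,v]$ of the partition of $J$ by $\pi$ contains at most one point $a\in H\Z$. Inserting $a$ changes the sum by $G_{a,v}(Y_a)-G_{a,v}(Y_u)$. For the first and the last such $a$ this is $\lesssim h^{1/3}$. For the others, $K^-:=[a-H,a]$ and $K:=[a,a+H]$ belong to $\cD_m(Y)$. By \eqref{con} and the H\"older continuity of $M$,
\[
|Y_a-Y_u|\lesssim h^{1/2-\kappa}+w(K^-).
\]
If $K^-$ is good, then $w(K^-)\le H^\gamma\le h^{1/2}$ by \eqref{eta}. So $Y_u\in B_K$, and by \eqref{Gest} and \eqref{mor} the change is $\lesssim m(h^{\alpha(1/2-\kappa)}\nu_K+H^4)$. These terms are summed as in \eqref{R2}. If $K^-$ is bad, then by \eqref{Gest} and \eqref{mor2} the change is
\[
\lesssim m\big(H^{\alpha/2-\kappa}+w(K^-)^\alpha\big)H^{\frac12-\frac1q}+mH^4 .
\]
There are at most $LH^{-\gamma}$ bad blocks, so the first part sums to $\lesssim mH^{1-\vartheta/2-\gamma-\kappa}$. The rest is summed as in \eqref{bad}. By \eqref{gam}, this proves \eqref{two2}.
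\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Put $\mathcal A_m(J):=\sum_{K\in\cD_m(Y),\,K\subset J}A_K$. By Proposition \ref{prop:two},
\[
|S_\pi(J)-\mathcal A_m(J)|\lesssim H^\eps\qquad\text{for every $m$-admissible }\pi .
\]
For large $m$, some dyadic grid $\pi_n$ is both $m$-admissible and $(m+1)$-admissible. Hence $|\mathcal A_{m+1}(J)-\mathcal A_m(J)|\lesssim H^\eps$, and $\mathcal A_m(J)$ converges, uniformly in $J$, to a limit $\mathcal I(J)$ with $|\mathcal I(J)-\mathcal A_m(J)|\lesssim H^\eps$. Every grid with small $h$ is $m$-admissible for some large $m$. Therefore $S_\pi(J)\to\mathcal I(J)$ as $h\to0$, uniformly in $\tau$ and $J$.

The sums $S_\pi$ are additive up to $O(h^{1/3})$, so $\mathcal I$ is additive. If $|J|<H$, then $\mathcal A_m(J)=0$ and $|\mathcal I(J)|\lesssim H^\eps$. So $\mathcal I$ is continuous. We now intersect the events obtained for all rational $\gamma$ and integer $L$.

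Finally, if $Y$ is adapted, then $S_{\pi_n}(J)=\int_Jg(r,Y_{u(r)})\dif W_r$ almost surely, where $u(r)$ is the last partition point before $r$. Since $g$ is locally bounded and continuous in $x$, this converges in probability to the It\^o integral.
\end{proof}

We also need the rate of convergence in summed form. Let $K',K''$ be the halves of $K$. If $\pi_n$ is $m$-admissible and $(m+1)$-admissible, then $S_{\pi_n}(K)=S_{\pi_n}(K')+S_{\pi_n}(K'')$. So \eqref{two1} at both levels gives $\sum_K|A_K-A_{K'}-A_{K''}|\lesssim H^\eps$. Summing over all levels from $m$ on, we obtain
\begin{equation}\label{stoch}
\sum_{K\in\cD_m(Y)}\Big|\int_Kg(r,Y_r)\dif W_r-A_K\Big|\lesssim H^\eps .
\end{equation}

\section{Path-by-path existence and uniqueness}\label{sec:4}
Take $g=\sigma$. Let $\Omega_0$ be an event of full probability on which the almost sure statements above hold for the countably many parameters involved, and on which every $X^{s,z}$ with $s$ dyadic and $z\in\bigcup_m\Lambda_m$ satisfies its It\^o equation. Fix $\omega\in\Omega_0$.

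For a controlled path $Y$, Theorems \ref{thm:int} and \ref{thm:drift} allow us to define the continuous additive function
\[
\Phi_{s,t}(Y):=\int_s^tb(r,Y_r)\dif r+\int_s^t\sigma(r,Y_r)\dif W_r .
\]
Then $Y$ is a path-by-path solution if and only if $Y_{s,t}=\Phi_{s,t}(Y)$ for all $s\le t$. For $K=[s,t]$ we have $X^K_t-z_K=\int_Kb(r,X^K_r)\dif r+A_K$. Thus \eqref{drift}, \eqref{stoch} and \eqref{close} give, for every controlled $Y$ and some $\eps>0$,
\begin{equation}\label{key}
\sum_{[s,t]\in\cD_m(Y)}\big|Y_s+\Phi_{s,t}(Y)-X^{s,Y_s}_t\big|\lesssim H^\eps .
\end{equation}
Theorem \ref{thm:main} follows from the next two propositions, together with \eqref{holX} and \eqref{flow}.

\subsection{Existence}
\begin{proposition}
For every $t_0$ and $x$, the path $Y:=X^{t_0,x}(\omega)$ is a path-by-path solution on $[t_0,1]$.
\end{proposition}
\begin{proof}
By \eqref{flow}, $Y_t=X^{s,Y_s}_t$ for $t_0\le s\le t$. Since $Y$ is bounded, \eqref{Xcon} shows that $Y$ is controlled, with $w=0$. Estimate \eqref{key} becomes
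\[
\sum_{[s,t]\in\cD_m(Y)}|\Phi_{s,t}(Y)-Y_{s,t}|\lesssim H^\eps .
\]
By additivity, $\Phi_{s,t}(Y)=Y_{s,t}$ for dyadic $s,t$. By continuity this holds for all $s,t$.
\end{proof}

\subsection{Uniqueness}
\begin{proposition}
Every path-by-path solution $Y$ on $[t_0,t_1]$ equals $X^{t_0,Y_{t_0}}(\omega)$.
\end{proposition}
\begin{proof}
Fix $T\in(t_0,t_1]$ and put $V(u):=X^{u,Y_u}_T$ for $u\in[t_0,T]$. This function is continuous. For $s\le t\le T$, \eqref{flow} and \eqref{holX} give
\[
|V(t)-V(s)|=\big|X^{t,Y_t}_T-X^{t,X^{s,Y_s}_t}_T\big|\lesssim|Y_t-X^{s,Y_s}_t|^{1-\kappa}.
\]
Since $Y_t=Y_s+\Phi_{s,t}(Y)$, H\"older's inequality and \eqref{key} yield
\[
\sum_{[s,t]\in\cD_m,\ [s,t]\subset[t_0,T]}|V(t)-V(s)|\lesssim H^{-\kappa}H^{\eps(1-\kappa)} .
\]
For small $\kappa$ the right side tends to $0$ as $m\to\infty$. So $V$ takes a single value at the dyadic points of $[t_0,T]$, and is therefore constant. In particular $Y_T=V(T)=V(t_0)=X^{t_0,Y_{t_0}}_T$.
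\end{proof}

\subsection{Relation to rough differential equations}
Let $\mathbb W_{s,t}:=\int_s^tW_{s,r}\otimes\mathrm dW_r$ be the It\^o iterated integral. Following \cite{Dav08} and \cite[Definitions 2.4 and 3.6]{HL26}, a continuous path $Y$ is an \emph{RDE solution} if $b(r,Y_r)$ is integrable and
\begin{equation}\label{rde}
Y_{s,t}=\int_s^tb(r,Y_r)\dif r+\sigma(s,Y_s)W_{s,t}+(\nabla\sigma\,\sigma)(s,Y_s)\mathbb W_{s,t}+J_{s,t},
\end{equation}
where $|J_{s,t}|\le w(s,t)^\theta$ for some control $w$ and some $\theta>1$.

\begin{proposition}\label{prop:rde}
Let Assumption \ref{ass} hold. Suppose also that $\nabla\sigma$ is jointly continuous, and that $t\mapsto\sigma(t,\cdot)$ is continuous and of bounded variation in the supremum norm. Then almost surely every RDE solution is a path-by-path solution, and hence a trajectory of the flow $X$.
\end{proposition}
The hypotheses on $\sigma$ hold under the assumptions of \cite{HL26}; see Lemma 3.5 there.
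\begin{proof}
Let $w_\sigma(s,t)$ be the variation of $\sigma$ over $[s,t]$, which is a control. Integration by parts gives, for all $x$,
\[
|M_{s,t}(x)-\sigma(s,x)W_{s,t}|\le w_\sigma(s,t)\osc_{[s,t]}W .
\]
Also $|\mathbb W_{s,t}|\lesssim(t-s)^{3/4}$ almost surely. So \eqref{rde} implies that $Y$ is controlled.

Now sum \eqref{rde} along $\pi_n$. The terms $J_{u,v}$ and $M_{u,v}(Y_u)-\sigma(u,Y_u)W_{u,v}$ vanish in the limit. The variables $2^n\mathbb W_I$, $I\in\cD_n$, are independent, centred and square integrable, with a law independent of $n$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely
\[
\sup_n\sum_{I\in\cD_n}|\mathbb W_I|<\infty,\qquad\lim_n\sum_{I\in\cD_n,\,I\subset K}\mathbb W_I=0\quad\text{for every dyadic }K.
\]
Approximation by step functions then gives $\sum\varphi_u\mathbb W_{u,v}\to0$ for every continuous path $\varphi$. Taking $\varphi_u=(\nabla\sigma\,\sigma)(u,Y_u)$ yields \eqref{eq}.
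\end{proof}

\appendix
\section{Non-uniqueness at the threshold}\label{app}
We prove Theorem \ref{thm:sharp}. The second solution is built from Faber--Schauder functions that anticipate the noise; see \cite{GIP16} for the use of this basis in pathwise integration. Put $U:=1+W^1$. For a path $Z$ on $[0,1]$, define the backward sums
\[
T_kZ(t):=\sum U_vZ_{u,v},
\]
taken over consecutive points $u<v$ of $(\pi_k\cap[0,t])\cup\{t\}$. If $Z$ is Lipschitz, then $T_kZ$ converges uniformly to $TZ:=\int_0^\cdot U\dif Z$. In this appendix $\|\cdot\|$ is the supremum norm.

\begin{lemma}\label{lem:Z}
Almost surely, for every $\tau=2^{-n_0}$ there is a nonzero $\frac12$-H\"older path $Z$ that vanishes outside $(0,\tau)$ and satisfies $\|T_kZ\|\to0$.
\end{lemma}
\begin{proof}
For $I\in\cD_n$ and $h=2^{-n}$, let $e_I$ be the tent function on $I$ of height $h^{1/2}$. Then $\int_IU\dif e_I=h\xi_I$. The $\xi_I$, $I\in\cD_n$, are independent centred Gaussian variables whose variance is positive and independent of $n$. Let $\mu:=\E|\xi_I|$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely
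\[
\sum_{I\in\cD_n,\,I\subset K}h|\xi_I|\to\mu|K|\ \text{ for every dyadic }K,\qquad\sup_n\sum_{I\in\cD_n}h^{1/2}\osc_IU<\infty .
\]
Fix such an $\omega$.

\textbf{Step 1 (one layer).} For a dyadic step function $\varphi$ supported in $[0,\tau]$ and large $n$, put
\[
Z^{\varphi,n}:=\mu^{-1}\sum_{I\in\cD_n}\varphi(I)\operatorname{sign}(\xi_I)\,e_I .
\]
The first limit above shows that $TZ^{\varphi,n}\to\int_0^\cdot\varphi$ uniformly. For $k\le n$ the path $Z^{\varphi,n}$ vanishes on $\pi_k$, so $\|T_kZ^{\varphi,n}\|\le C\|\varphi\|h^{1/2}$. For $k>n$, the increments of $e_I$ over a complete interval $I$ sum to zero. So $e_I$ contributes at most $2h^{1/2}\osc_IU$ to $T_k$ if $I\subset[0,t]$, and at most $2h^{1/2}\|U\|$ if $t\in I$. Hence
\[
\sup_k\|T_kZ^{\varphi,n}\|\le C\|\varphi\|,
\]
with $C=C(\omega)$ independent of $n$ and $\varphi$.

\textbf{Step 2 (many layers).} Let $F$ be continuous, with $F(0)=0$, and constant on $[\tau,1]$. Let $\delta>0$. We claim that there is a finite combination $Z$ of tents $e_I$ with $I\subset[0,\tau]$, of arbitrarily high levels and with coefficients bounded by $1$, such that
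\begin{equation}\label{layers}
\|TZ-F\|\le4\delta,\qquad\sup_k\|T_kZ\|\le\|F\|+4\delta .
\end{equation}
Choose $\varphi$ with $\|\int_0^\cdot\varphi-F\|\le\delta$. Then choose $j$ with $C\|\varphi\|\le j\delta$ and $\|\varphi\|\le j\mu$. Put $Z:=j^{-1}\sum_{i=1}^jZ^{\varphi,n_i}$, where $n_1<\dots<n_j$ are so large and so sparse that
\[
\|TZ^{\varphi,n_i}-F\|\le2\delta,\qquad\sup_{k\le n_i}\|T_kZ^{\varphi,n_i}\|\le\delta,\qquad\sup_{k>n_{i+1}}\|(T_k-T)Z^{\varphi,n_i}\|\le\delta .
\]
The last condition is imposed for $i<j$. For each $k$, all but at most one of the functions $T_kZ^{\varphi,n_i}$ are within $3\delta$ of $0$ or of $F$. The remaining one contributes at most $\delta$ to $T_kZ$. This proves \eqref{layers}.

\textbf{Step 3 (iteration).} Let $Z_0:=e_{[0,\tau]}$. For $i\ge1$ let $Z_i$ be given by Step 2, with
\[
F_i:=-T(Z_0+\dots+Z_{i-1}),\qquad4\delta=2^{-i},
\]
using only levels higher than those used before. Then $\|F_{i+1}\|\le2^{-i}$, and $\sup_k\|T_kZ_i\|\le3\cdot2^{-i}$ for $i\ge2$.

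Put $Z:=\sum_iZ_i$. Its coefficients are bounded by $1$, so
\[
|Z_{s,t}|\le C\sum_n\min\{2^{-n/2},2^{n/2}|t-s|\}\le C|t-s|^{1/2}.
\]
Moreover $Z_{\tau/2}=\tau^{1/2}\neq0$. By dominated convergence, $T_kZ=\sum_iT_kZ_i$ converges uniformly to $\sum_iTZ_i=-\lim_iF_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $x=(1,0)$. Choose $\psi\in C_c^\infty(\R^2)$ with $\psi(y)=y_2/y_1$ on $B(x,\frac12)$, and put
\[
\sigma(y):=\begin{pmatrix}1&0\\\psi(y)&1\end{pmatrix}.
\]
This matrix is bounded with determinant $1$, hence uniformly elliptic. The first component of $X:=X^{0,x}$ is $U$. Choose $\tau=2^{-n_0}$ such that $X$ stays in $B(x,\frac14)$ on $[0,\tau]$. Take $Z$ from Lemma \ref{lem:Z}, and put $Y:=X+(0,\lambda ZU)$. Here $\lambda>0$ is so small that $Y$ stays in $B(x,\frac12)$ on $[0,\tau]$.

Then $Y\ne X$, and $\psi(Y_u)=\psi(X_u)+\lambda Z_u$ for all $u\in[0,1]$. Since $(ZU)_{u,v}=Z_uU_{u,v}+U_vZ_{u,v}$, we get
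\[
Y_{u,v}-\sigma(Y_u)W_{u,v}=X_{u,v}-\sigma(X_u)W_{u,v}+(0,\lambda U_vZ_{u,v}).
\]
By \eqref{Xcon} and Lemma \ref{lem:Z}, the right side is $O(|v-u|^{1/2})$. Its sum along $\pi_k$ over $[0,t]$ tends to zero, because $X$ satisfies \eqref{eq} and $\|T_kZ\|\to0$. Thus $Y$ satisfies \eqref{eq}.
\end{proof}

\end{document}
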